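\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\numberwithin{equation}{section}

\begin{document}

\title[Partial Faltings heights]{Partial Faltings heights and the failure of arithmetic semipositivity}
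\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hodge bundle of abelian varieties over number fields is not semipositive, even up to a constant. With real multiplication by a field of degree $g\geq2$, the least degree of an eigenline at Faltings height about $h$ is $-\frac{g-1}{2g}\log h+O(1)$. On a compact unitary Shimura variety attached to a Hermitian space, the height of a product of partial Hodge bundles is bounded below if and only if that product is nef modulo almost every prime.
\end{abstract}

\subjclass[2020]{Primary 14G35; Secondary 11G50, 14G40, 11F41.}
\keywords{Hodge bundle, Faltings height, Hasse invariant, Shimura varieties, essential minimum}
\maketitle

\section{Introduction}

Let $\Omega$ be the bundle of invariant differentials of a semistable family of polarized abelian varieties. Three facts about its positivity are classical:
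\begin{enumerate}
\item[(Po1)] Over a complex projective curve, every quotient of $\Omega$ has non-negative degree \cite{Gr}.
\item[(Po2)] Over a projective curve in characteristic $p$, a quotient of $\Omega$ can have negative degree \cite{MB}.
\item[(Po3)] Over the integers of a number field, the normalized Arakelov degree of $\det\Omega$ is bounded below independently of the field \cite{Fa}.
\end{enumerate}
This leaves open whether number fields behave as in (Po1) or as in (Po2). Are the degrees of all quotients of $\Omega$ bounded below?

The question is natural on a unitary Shimura variety, where $\det\Omega$ is a product of line bundles $\omega_\tau$ indexed by the embeddings of a CM field. Each $\omega_\tau$ is nef in characteristic zero. Goldring and Nicole \cite{GN} showed that a power of each $\omega_\tau$ also has a non-zero section modulo every good prime, the $\tau$-Hasse invariant. They lift a product of powers of these sections to characteristic zero, for which the ampleness of $\det\Omega$ is essential. One would like to know how much positivity the individual factors keep over $\Z$.

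We prove that their heights are in general unbounded below, and we find the order of magnitude of the failure. It is logarithmic in the Faltings height. Number fields thus lie strictly between (Po1) and (Po2), where the failure is linear.

The mechanism is the following. When Frobenius moves $\tau$, the vanishing locus of the $\tau$-Hasse invariant can contain rational curves on which $\omega_\tau$ is negative. An automorphic form of very unbalanced weight $k$ vanishes along such a curve to order $\gg|k|/p$. A suitable CM point lies on these curves for a positive density of primes, and $\sum(\log p)/p$ diverges. Hence integral forms of unbalanced weight have very large norm. A duality theorem of Balla\"y and of Qu and Yin converts the absence of small forms into the existence of small points. When there is a cusp, it can replace the CM point, and for Hilbert modular varieties it gives the exact constant.

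\subsection{Main Results}\label{sec main}
Let $A$ be a polarized abelian variety over $\Qbar$, and let $L$ be a number field over which it is defined and semistable. Write $\Omega_A$ for the $\calO_L$-module of invariant differentials on the N\'eron model. The Riemann forms of the polarization make it a hermitian vector bundle. All Arakelov degrees are divided by $[L:\Q]$. Put
\[ h(A)=\adeg\Omega_A,\qquad h^+(A)=\max(1,h(A)). \]
Then $h(A)$ is the stable Faltings height, up to a constant depending on $\dim A$ and the degree of the polarization.

Suppose the integers $\calO_F$ of a totally real or CM field act on $A$, and the Rosati involution induces complex conjugation on $F$. Let $\calT$ be the set of embeddings $F\to\Qbar$. For $\tau\in\calT$ and $L$ large, let $\Omega_{A,\tau}$ be the largest torsion-free quotient of $\Omega_A$ on which $\calO_F$ acts through $\tau$. The \emph{partial Faltings height} is
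\[ h_\tau(A)=\adeg\Omega_{A,\tau}. \]

\begin{thm}\label{th hilbert}
Let $F$ be totally real of degree $g\geq2$, and let $S$ be the Hilbert modular variety of principally polarized abelian $g$-folds with real multiplication by $\calO_F$. There is a constant $C=C(F)$ such that the following holds for every $\tau\in\calT$.
\begin{enumerate}
\item[(a)] Every $A\in S(\Qbar)$ satisfies
\[ h_\tau(A)\geq-\frac{g-1}{2g}\log h^+(A)-C. \]
\item[(b)] For every $X\geq1$, the points $A\in S(\Qbar)$ with $C^{-1}X\leq h^+(A)\leq CX$ and
\[ h_\tau(A)\leq-\frac{g-1}{2g}\log h^+(A)+C \]
are Zariski dense.
\end{enumerate}
\end{thm}

Let $\mu_{\min}(A)$ be the infimum of the slopes (degree divided by rank) of the non-zero torsion-free quotients of $\Omega_A$, over all $L$.

\begin{thm}\label{th siegel}
Every polarized abelian variety $A$ over $\Qbar$ satisfies
\[ \mu_{\min}(A)\geq-\log h^+(A)-C, \]
where $C$ depends only on $\dim A$ and the degree of the polarization. For $g\geq2$, the function $\mu_{\min}$ is unbounded below on every dense open subset of the Siegel variety $\mathcal A_g$.
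\end{thm}

Now let $F$ be a CM field. Consider the moduli scheme of abelian varieties of a given dimension with an $\calO_F$-action as above, a polarization of a given degree and a full level structure of level at least $3$. Let $S$ be one of its connected components over $\Qbar\subset\C$. The rational homology of a point of $S$ is a Hermitian space $V$ over $F$, and $S$ is a connected Shimura variety for $\mathrm U(V)$. Assume $V$ is anisotropic, so that $S$ is projective. The signatures are arbitrary. Let $\omega_\tau$ be the determinant of the $\tau$-part $\Omega_\tau$ of the Hodge bundle. For $k\in\Z_{\geq0}^{\calT}$ put
\[ \omega^k=\bigotimes_\tau\omega_\tau^{k_\tau},\qquad h_k=\sum_\tau k_\tau h_\tau,\qquad |k|=\sum_\tau k_\tau. \]
All the bundles $\omega^k$ are nef on $S$.

\begin{thm}\label{th unitary}
The following conditions on $k$ are equivalent.
\begin{enumerate}
\item[(i)] The height $h_k$ is bounded below on $S(\Qbar)$.
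\item[(ii)] The height $h_k$ is bounded below on a dense open subset of $S$.
\item[(iii)] The bundle $\omega^k$ is ample or torsion.
\item[(iv)] The reduction of $\omega^k$ is nef at all but finitely many primes.
\end{enumerate}
If they fail, there is $c>0$ such that, for every $X$, the points with $h\geq X$ and $h_k\leq-c\log h^+$ are Zariski dense in $S$.
\end{thm}

By Theorem~\ref{th siegel}, the order $\log h^+$ is optimal here too.

\begin{rmk}
The rational curves we use are variants of those of Moret-Bailly \cite{MB}; for unitary and Hilbert modular varieties see Helm \cite{He} and Tian and Xiao \cite{TX}. That nef bundles on such varieties can lose nefness modulo infinitely many primes is known, see Langer \cite{Lan}. So is the divisibility of mod $p$ Hilbert modular forms of unbalanced weight by partial Hasse invariants \cite{DK}. Our lower bounds follow the slope method of Bost \cite{Bo1,Bo2}; earlier estimates for the slopes of $\Omega_A$ are in \cite{Bo1,Ga}. The new points are that the degrees do tend to $-\infty$ over number fields, and the rate at which they do so.
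\end{rmk}

\begin{rmk}
We determine the best constant only in Theorem~\ref{th hilbert}. In Theorem~\ref{th siegel} the best coefficient of $\log h^+$ lies between $\frac{g-1}{2g}$ and $1$, and we do not know its value. The points of negative height are obtained by duality, and the proof does not exhibit one.
\end{rmk}

\subsection{Application to nef line bundles}
The height of an ample line bundle is bounded below. For nef bundles this fails because of non-torsion elements of $\operatorname{Pic}^0$, and one might hope to repair it by changing the bundle within its numerical class. That is not possible.

\begin{cor}\label{cor nef}
There are a smooth projective surface $S$ over $\Qbar$ and a line bundle $\calL$ on $S$, with a smooth semipositive metric, such that the Weil height of every line bundle numerically equivalent to $\calL$ is unbounded below on every dense open subset of $S$. In particular, no such bundle underlies a nef adelic line bundle.
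\end{cor}

\section{Preliminaries on heights and small sections}\label{sec prelim}

The eigenspaces of $F$ in $\Omega_A\otimes\C$ are orthogonal. The map $\Omega_A\to\bigoplus_\tau\Omega_{A,\tau}$ is injective, and its cokernel is killed by the discriminant of $F$. Together with (Po3) this gives
\begin{equation}\label{eq sum}
\sum_\tau h_\tau=h+O(1)=h^++O(1).
\end{equation}

Let $K\subset\Qbar$ be a finite Galois extension of $\Q$ containing the conjugates of $F$. Let $\overline S$ be a smooth, projective, geometrically connected variety over $K$. Suppose it carries a semi-abelian scheme with an $\calO_F$-action, which over a dense open $S$ is a polarized abelian scheme as in \S\ref{sec main}. The line bundles $\omega_\tau$ are then defined on $\overline S$.

For every place $v$ of $K$, the fibres of $\omega_\tau$ over $S(\overline K_v)$ have a natural norm $\|\cdot\|_v$. It comes from the polarization if $v$ is archimedean, and from the N\'eron model over a field of semistable reduction otherwise. These norms compute $h_\tau$. We assume:
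\begin{enumerate}
\item[$(*)$] For each $\iota:K\to\C$, there is a continuous metric $\|\cdot\|'_\iota$ on $\omega_\tau$ over $\overline S_\iota(\C)$ with $\|\cdot\|'_\iota\leq\|\cdot\|_\iota$ over $S_\iota(\C)$.
\end{enumerate}
If $S=\overline S$, we take $\|\cdot\|'_\iota=\|\cdot\|_\iota$. Fix a normal, flat, projective model $\calS$ of $\overline S$ over $\calO_K$ and extensions of the $\omega_\tau$ to line bundles on it. They define norms $\|\cdot\|'_v$ at the finite places, and hence Weil heights $h'_k$.

\begin{lem}\label{lem model}
There are constants $c_v\geq0$, zero for almost all finite $v$, such that $|\log(\|\cdot\|_v/\|\cdot\|'_v)|\leq c_v$ on each $\omega_\tau$. Hence $h_k\leq h'_k+C|k|$ with $C$ independent of $k$. If $S=\overline S$, then $h_k$ is a Weil height for $\omega^k$.
\end{lem}

\begin{proof}
By Gabber's lemma \cite{De}, there is a proper surjection $\calS'\to\calS$, with $\calS'$ integral and normal, such that the pullback of the abelian scheme extends to a semi-abelian scheme over $\calS'$. On $\calS'_K$ it agrees with the pullback of the given one, since semi-abelian extensions over a normal base are unique. At an integral point of $\calS'$ it specializes to the identity component of the N\'eron model. So the N\'eron norms on the Hodge bundle become model norms on $\calS'_K$. Two systems of model norms on a vector bundle over a proper variety have bounded ratio at each place and agree at almost all places. Compare with the direct sum of models of the summands $\Omega_\tau$, and take quotients and determinants.
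\end{proof}

For a real function $\phi$ on $S(\Qbar)$, its \emph{essential minimum} $\ess(\phi)$ is the infimum of the $t$ for which $\{\phi\leq t\}$ is Zariski dense.

\begin{thm}[Qu--Yin \cite{QY}]\label{th QY}
Let $\overline{\calL}$ be a line bundle on $\calS$ with continuous hermitian metrics and big generic fibre. If $t<\ess(h_{\overline{\calL}})$, then for some $m\geq1$ there is a non-zero section of $\calL^m$ over $\calS$ whose supremum norm is at most $e^{-mt}$ at every archimedean place.
\end{thm}

What is proved in \cite{QY} is that an adelic line bundle with non-negative essential minimum is pseudo-effective. The form above follows, because $\overline{\calL}$ becomes arithmetically big after scaling its metrics, and the sum of a pseudo-effective and a big bundle is big. Balla\"y \cite{Ba} had proved the theorem for semipositive $\overline{\calL}$. We need the general case, as our bundles are not nef on the special fibres.

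\begin{cor}\label{cor small}
Let $Z\subset\coprod_\iota S_\iota(\C)$ be compact. There is a constant $C$ with the following property. If $\omega^k$ is big and $t<\ess(h_k)$, then there are $m\geq1$ and a non-zero $f\in H^0(\calS,\omega^{mk})$ such that
\begin{equation}\label{eq small}
\log\|f\|_\iota\leq m(-t+C|k|)\ \text{ on }Z,\qquad
\log\|f\|_v\leq c_vm|k|\ \text{ for finite }v.
\end{equation}
\end{cor}

\begin{proof}
Apply Theorem~\ref{th QY} to $h'_k$, using Lemma~\ref{lem model}. The two archimedean metrics on $\omega_\tau$ have bounded ratio on $Z$.
\end{proof}

\section{The logarithmic lower bound}\label{sec lower}

Let $A$ be a polarized abelian variety of dimension $g$ over $L$, and let $\mathcal M$ be a symmetric ample line bundle inducing the polarization. We enlarge $L$ freely. In this section $C$ denotes constants depending only on $g$ and the degree of the polarization, and on $F$ when $F$ is present.

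Let $D\geq1$ and $E=H^0(A,\mathcal M^{3D})$. We recall the following from \cite[\S4]{Bo1}. There are a smooth group scheme $\mathcal A$ over $\calO_L$ extending $A$, with semi-abelian identity component, and an extension of $\mathcal M^{3D}$ to a hermitian line bundle on $\mathcal A$. This bundle has translation invariant curvature and is isometrically trivial along the zero section. Its module of sections $\calE$, with the $L^2$-norms for the Haar probability measures, is a \emph{semistable} hermitian vector bundle, and Bost's formula for its slope gives
\begin{equation}\label{eq bost}
\widehat\mu(\calE)\geq-\tfrac12h(A)-C.
\end{equation}

Let $\mathcal Q$ be a torsion-free quotient of $\Omega_A$ of rank one, and let $\ell=\mathcal Q^\vee\subset\Lie\mathcal A$. Let $E_j\subset E$ be the space of sections vanishing to order at least $j$ along the formal curve $\exp(\ell_L)$. The $j$-th Taylor coefficient is a map
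\[ \varphi_j:E_j\longrightarrow\mathcal Q_L^{\otimes j} \]
with kernel $E_{j+1}$. Let $J$ be the set of $j$ with $\varphi_j\neq0$. Let $h(\varphi_j)$ be the normalized sum over all places of the logarithms of the operator norms of $\varphi_j$.

We say that we are in the \emph{RM case} if $A$ is as in Theorem~\ref{th hilbert} and $\mathcal Q=\Omega_{A,\tau}$. Put $\theta=1-1/g$ in the RM case, and $\theta=1$ in general.

\begin{lem}\label{lem evaluation}
For $j\in J$, with the convention $0\log0=0$,
\[ h(\varphi_j)\leq(\theta-\tfrac12)\,j\log j+\tfrac12\,j\log D+Cj+C(h^+(A)+\log D). \]
\end{lem}

\begin{proof}
Let $v$ be a finite place above $p$. A generator $\partial$ of $\ell\otimes\calO_v$ is an invariant derivation of $\mathcal A$ over $\calO_v$. In a local trivialization, $\varphi_j(s)$ takes the value $\partial^js(0)/j!$ on $\partial^{\otimes j}$. So $\|\varphi_j\|_v\leq|j!|_v^{-1}$, and the finite places contribute at most $j\log j$.

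In the RM case, let $\mathfrak p$ be the prime of $F$ induced by $v$ and $\tau$, and suppose $F_{\mathfrak p}=\Q_p$. The idempotent of $\calO_F\otimes\Z_p$ attached to $\mathfrak p$ cuts out a direct factor of the formal group of $\mathcal A$ over $\calO_v$. This factor is a smooth formal group of dimension one with Lie algebra $\ell\otimes\calO_v$, so its generic fibre is $\exp(\ell_{L_v})$. An integral section restricts to an integral power series on it, whence $\|\varphi_j\|_v\leq1$.

Let $n_p$ be the number of $\mathfrak p\mid p$ with $F_{\mathfrak p}=\Q_p$. The places just considered have total weight $n_p/g$ among the places above $p$. Mertens' theorem for $F$ gives $\sum_{p\leq j}n_p(\log p)/p=\log j+O(1)$. So in the RM case the finite places contribute at most
\[ \sum_{p\leq j}\Big(1-\frac{n_p}{g}\Big)\ord_p(j!)\log p\leq\Big(1-\frac1g\Big)j\log j+Cj. \]

Now let $\iota:L\to\C$. A section $s$ corresponds to a theta function $\vartheta$ on $\Lie A_\iota$ with $\|s(z)\|=|\vartheta(z)|e^{-3\pi D|z|^2/2}$. Cauchy's inequality on the line $\ell\otimes\C$, on the circle $|z|^2=j/(3\pi D)$, gives
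\[ \|\varphi_j(s)\|\leq(3\pi eD/j)^{j/2}\,\|s\|_\infty. \]
Let $r_\iota$ be the length of a shortest non-zero period. The mean value inequality on a ball of radius $\min(D^{-1/2},r_\iota/2)$ gives
\[ \|s\|_\infty\leq C\max(D^{1/2},r_\iota^{-1})^g\,\|s\|_{L^2}. \]
By Masser's matrix lemma (see \cite{Au}), the average of $r_\iota^{-2}$ over $\iota$ is at most $Ch^+(A)$. Adding the contributions proves the lemma.
\end{proof}

\begin{lem}\label{lem slope}
Suppose $J\cap[0,T]$ has $R\geq2$ elements. Then
\[ \adeg\mathcal Q\geq-(\theta-\tfrac12)\log T-\tfrac12\log D-C-C\,\frac{h^+(A)+\log D}{R}. \]
\end{lem}

\begin{proof}
The quotient $\calE/(\calE\cap E_{T+1})$ has rank $R$. By semistability its degree is at least $R\,\widehat\mu(\calE)$. Its graded pieces have rank one and embed in $\mathcal Q_L^{\otimes j}$ by $\varphi_j$. Thus
\[ R\,\widehat\mu(\calE)\leq\sum_{j\in J,\ j\leq T}\big(j\,\adeg\mathcal Q+h(\varphi_j)\big). \]
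Insert \eqref{eq bost} and Lemma~\ref{lem evaluation}, use $\theta\geq\frac12$, and divide by $\sum j\geq R(R-1)/2$.
\end{proof}

\begin{prop}\label{prop lower}
One has $\mu_{\min}(A)\geq-\log h^+(A)-C$.
\end{prop}

\begin{proof}
As $\mathcal M^3$ is very ample, it has sections $s_0,s_1$ of orders exactly $0$ and $1$ along $\exp(\ell_L)$. The products $s_0^{D-j}s_1^j$ show that $J\supset\{0,\dots,D\}$. Lemma~\ref{lem slope} with $T=D=\lceil h^+(A)\rceil$ gives the bound for quotients of rank one.

By the absolute Siegel lemma \cite{RT}, a hermitian bundle of rank at most $g$ and slope $\mu$ acquires, over a finite extension, a line subbundle of degree at least $\mu-C$. Apply this to the dual of an arbitrary quotient of $\Omega_A$.
\end{proof}

\begin{proof}[Proof of {\rm Theorem~\ref{th hilbert}(a)}]
The smallest abelian subvariety of $A$ whose Lie algebra contains $\ell$ is stable under $\calO_F$. Its dimension is then a positive multiple of $g$, so it is $A$.

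We use Philippon's zero estimate \cite[Th.~2.1]{Ph} in the following case. If a line $\ell$ is tangent to no proper abelian subvariety, then a non-zero section of $\mathcal M^{3D}$ vanishes along $\exp(\ell)$ to order at most $CD^g$. The constant depends only on $g$, because the embedding by $\mathcal M^3$ is projectively normal of degree $3^gg!$ and has a complete system of addition laws of bidegree $(2,2)$ \cite{LR}.

So Lemma~\ref{lem slope} applies with $T\leq CD^g$ and $R=\dim E=(3D)^g$. Take $D=\lceil h^+(A)^{1/g}\rceil$. Then
\[ h_\tau(A)\geq-\Big(\frac12-\frac1g\Big)g\log D-\frac12\log D-C=-\frac{g-1}2\log D-C. \qedhere \]
\end{proof}

\section{The essential minimum on Hilbert modular varieties}\label{sec hilbert}

Let $F$ be totally real of degree $g\geq2$. We may replace the variety of Theorem~\ref{th hilbert} by a geometric component $S$ of its cover of full level $3$. Let $\overline S$ be a smooth projective toroidal compactification, and take $K$ large enough that the cusps are defined over it. By Shimizu's dimension formula \cite{Sh}, $\omega^k$ is big when all $k_\tau$ are positive. For such $k$ put $\bar k=(\prod_\tau k_\tau)^{1/g}$.

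We recall the properties of $q$-expansions that we need \cite{Ra}, \cite[Ch.~I]{Ka}. Each of the finitely many cusps has an associated lattice $\Lambda\subset F$. A section $f$ of $\omega^k$ has an expansion $\sum a(\xi)q^\xi$ there, with $a(\xi)\in K$ and $\xi\in\Lambda$ zero or totally positive. If the $k_\tau$ are not all equal, then $a(0)=0$.

For $\iota:K\to\C$, write $\xi_\tau=\iota\tau(\xi)$. In the coordinates $z_\tau=x_\tau+iy_\tau$ of the cusp on $S_\iota(\C)$,
\begin{equation}\label{eq norm}
\|f\|_\iota=\prod_\tau(b_\tau y_\tau)^{k_\tau/2}\;\Big|\sum_\xi\iota(a(\xi))\,e^{2\pi i\sum_\tau\xi_\tau z_\tau}\Big|.
\end{equation}
The constants $b_\tau>0$ depend only on $\iota$ and the cusp. The $y_\tau$ are bounded below in a toroidal chart near the boundary, so $(*)$ holds. By reduction theory there is $c_0>0$ such that every complex point is represented, at some cusp, by a point $z$ with $\prod y_\tau\geq c_0$.

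\begin{lem}\label{lem integral}
There are constants $c'_v$, zero for almost all finite $v$, such that $\log\|f\|_v\leq c_v|k|$ on $S(\overline K_v)$ implies $\log|a(\xi)|_v\leq c'_v|k|$ for all cusps and all $\xi$.
\end{lem}

\begin{proof}
Let $q:\Lambda\to\overline K_v^\times$ be a homomorphism with $|q^\xi|_v=|p|_v^{\Tr(\xi y)}$ for a totally positive $y\in F$. Mumford's construction attaches to $q$ a totally degenerate point of $S(\overline K_v)$. The value of $f$ there is $\sum a(\xi)q^\xi$ times the canonical generator of $\omega^k$. The N\'eron lattice of $\omega_\tau$ is the canonical generator times a fractional ideal depending only on the cusp. Take the supremum over all $q$ with the same $y$, and then let $y\to0$.
\end{proof}

The next lemma is a Sturm bound in terms of the geometric mean of the weights.

\begin{lem}\label{lem sturm}
There is a constant $\lambda_0$, depending only on $S$, with the following property. Let $f\neq0$ be a cusp form of weight $k$, with all $k_\tau>0$. For $m$ large, $f^m$ has, at some cusp, a non-zero coefficient $a(\xi)$ with $\Nm(\xi)^{1/g}\leq\lambda_0m\bar k$.
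\end{lem}

\begin{proof}
Work at one complex place, and scale $f$ so that $\max\|f\|=1$. Choose a cusp and a point $z$ with $\|f(z)\|=1$ and $\prod y_\tau\geq c_0$. Put $l=mk$, and let $a(\xi)$ be the coefficients of $f^m$ at this cusp.

Compute $a(\xi)$ by integrating over the torus at height $y'_\tau=l_\tau/(4\pi\xi_\tau)$, and use $\|f^m\|\leq1$. This shows that the term of index $\xi$ in \eqref{eq norm}, evaluated at $z$, has absolute value at most
\[ \prod_\tau\big(t_\tau e^{1-t_\tau}\big)^{l_\tau/2},\qquad t_\tau=\frac{4\pi\xi_\tau y_\tau}{l_\tau}. \]
Define $\lambda_0$ by $(4\pi\lambda_0)^gc_0=2^g$, and suppose the conclusion fails for $m$. Then $t=\max_\tau t_\tau\geq2$ whenever $a(\xi)\neq0$. Every factor is at most $1$, and $te^{1-t}\leq e^{-t/10}$ for $t\geq2$. So the term is at most $e^{-mt/20}$.

The number of totally positive $\xi\in\Lambda$ with $t\leq R$ is $O((mR)^g)$, with a constant depending on $f$ but not on $m$. The sum of all the terms therefore tends to $0$ as $m\to\infty$. This contradicts $\|f^m(z)\|=1$.
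\end{proof}

\begin{prop}\label{prop ess hilbert}
There is a constant $C$ such that, if the $k_\tau$ are positive and not all equal, then
\[ \ess(h_k)\leq-\frac12\sum_\tau k_\tau\log\frac{k_\tau}{\bar k}+C|k|. \]
\end{prop}

\begin{proof}
Let $Z$ be the union, over all $\iota$ and all cusps, of the images of the hypersurfaces $\prod y_\tau=1$. It is compact by Dirichlet's unit theorem. Let $t<\ess(h_k)$, and let $f$ be given by Corollary~\ref{cor small}, of weight $l=mk$.

The bounds \eqref{eq small} pass to powers of $f$. By Lemma~\ref{lem sturm} we may thus assume that $f$ has a coefficient $a=a(\xi)\neq0$ with
\[ \lambda:=\Nm(\xi)^{1/g}/\,\bar l\leq\lambda_0. \]
For each $\iota$, compute $\iota(a)$ on the torus at height $y_\tau=\lambda l_\tau/\xi_\tau$. This torus lies in $Z$, and $\sum\xi_\tau y_\tau=\lambda|l|$. Therefore
\[ \log|\iota(a)|\leq-mt-\frac12\sum_\tau l_\tau\log\frac{\lambda l_\tau}{\iota\tau(\xi)}+C|l|. \]
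For fixed $\tau$, the average of $\log\iota\tau(\xi)$ over $\iota$ is $\frac1g\log\Nm(\xi)=\log(\lambda\bar l)$. By Lemma~\ref{lem integral} the finite places contribute at most $C|l|$ to the product formula for $a$. We get
\[ 0\leq-mt-\frac12\sum_\tau l_\tau\log\frac{l_\tau}{\bar l}+C|l|. \]
Divide by $m$, and let $t$ tend to $\ess(h_k)$.
\end{proof}

\begin{proof}[Proof of {\rm Theorem~\ref{th hilbert}(b)}]
We may take $X$ to be an integer. Put $\kappa=(g-1)/(2g)$. Choose $k_\tau=X+1$ and all other weights equal to $1$. Then $\frac12\sum_\rho k_\rho\log(k_\rho/\bar k)=\kappa X\log(X+1)$. By Proposition~\ref{prop ess hilbert} and \eqref{eq sum}, a Zariski dense set of points satisfies
\begin{equation}\label{eq dense}
h_\tau+\frac{h^+}X\leq-\kappa\log X+C.
\end{equation}
Put $u=h^+/X$. Combining \eqref{eq dense} with part (a) gives $u-\kappa\log u\leq C$. So $u$ lies in a fixed compact subset of $(0,\infty)$, and \eqref{eq dense} is the required bound.
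\end{proof}

\begin{proof}[Proof of {\rm Theorem~\ref{th siegel}}]
The first assertion is Proposition~\ref{prop lower}. Let $U\subset\mathcal A_g$ be dense and open, and take any $F$ of degree $g$. Hecke orbits in $\mathcal A_g$ are dense, and Hecke correspondences are finite \'etale. So there are an integer $N$ and a dense open $S'\subset S$ such that every $A\in S'(\Qbar)$ has an isogeny to a point $A'$ of $U$ which multiplies the polarization by $N$.

The isogeny maps the N\'eron Lie algebra of $A$ into that of $A'$, and it multiplies the archimedean norms by $N^{1/2}$. Hence $\mu_{\min}(A')\leq h_\tau(A)+\frac12\log N$. Now apply Theorem~\ref{th hilbert}(b).
\end{proof}

\section{Rational curves in the vanishing loci of the Hasse invariants}\label{sec curves}

From now on $S$ is as in Theorem~\ref{th unitary}, and $n=\dim_FV$. We have
\[ S(\C)=\Gamma\backslash\prod_wX_w. \]
Here $\Gamma$ is a congruence subgroup of $\mathrm U(V)$, and $w$ runs over the archimedean places of $F$ at which $V$ is indefinite. We call these places \emph{non-compact}. For a place $w=\{\tau,\bar\tau\}$ put $k_w=k_\tau+k_{\bar\tau}$.

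The bundle $\omega_\tau\otimes\omega_{\bar\tau}^{-1}$ is the determinant of the $\tau$-part of $H^1_{\rm dR}$. It is torsion, because the determinants of elements of $\Gamma$ are roots of unity. So $\omega_\tau$ is torsion if $V$ is definite at $w$. Otherwise $\omega_\tau$ and $\omega_{\bar\tau}$ have the same curvature, a positive multiple of the invariant K\"ahler form of $X_w$. Consequently, condition (iii) of Theorem~\ref{th unitary} fails exactly when there are non-compact places $w,w'$ with
\begin{equation}\label{eq bad}
k_w>0,\qquad k_{w'}=0.
\end{equation}

Fix two distinct non-compact places $w=\{\tau,\bar\tau\}$ and $w'=\{\tau',\bar\tau'\}$. An orthogonal basis $v_1,\dots,v_n$ of $V$ determines a CM point $x$ of $S$. Its abelian variety $A_x$ is $F$-linearly isogenous to a product $\prod A_i$, where $A_i$ has CM by $\calO_F$. The signs of $v_i$ determine the set $\Phi_i$ of embeddings occurring in $\Omega_{A_i}$. By weak approximation we can give $v_1$ any signs at $w$ and $w'$, and then give $v_2\in v_1^\perp$ the opposite ones. We choose them so that
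\begin{equation}\label{eq types}
\tau\in\Phi_1,\quad\tau'\notin\Phi_1,\qquad\qquad\tau\notin\Phi_2,\quad\tau'\in\Phi_2.
\end{equation}
Take $K$ large enough that $x$, the $A_i$ and the isogeny are defined over it, and then choose $\calS$.

Call a rational prime $p$ \emph{good} if the following conditions hold. They exclude finitely many primes.
\begin{itemize}
\item It is odd, unramified in $K$, and prime to the level and to the degrees of the polarization and of the isogeny.
\item Above $p$, the model $\calS$ is smooth and is a component of the moduli scheme, and the $\omega_\rho$ are its Hodge line bundles.
\item Above $p$, the cotangent bundle of $\calS$ is a subbundle of a sum of copies of $(\det\Omega)^{c_1}$. Here $c_1$ is a fixed integer for which this is true on $S$.
\end{itemize}
Let $\mathcal P$ be the set of places $v$ of $K$, above good primes, whose Frobenius $\sigma$ satisfies $\sigma\tau=\tau'$. By Chebotarev's theorem,
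\begin{equation}\label{eq cheb}
\frac1{[K:\Q]}\sum_{v\in\mathcal P,\ p\leq Y}\frac{\log\Nm v}p\sim\frac{\log Y}{[F:\Q]}\qquad(Y\to\infty).
\end{equation}
For $v\in\mathcal P$, let $\mathbf k$ be an algebraic closure of the residue field, $W=W(\mathbf k)$, and $\bar x\in\calS(\mathbf k)$ the reduction of $x$.

\begin{prop}\label{prop pencil}
For every $v\in\mathcal P$ there are a morphism $\gamma:\PP^1_{\mathbf k}\to\calS_{\mathbf k}$ through $\bar x$ and an integer $e\geq1$ such that
\[ \deg\gamma^*\omega_\rho=\begin{cases}-e&\text{if }\rho\in\{\tau,\bar\tau\},\\ pe&\text{if }\rho\in\{\tau',\bar\tau'\},\\ 0&\text{otherwise.}\end{cases} \]
\end{prop}

In particular, the image of $\gamma$ lies in the vanishing locus of the $\tau$-Hasse invariant of \cite{GN}, which is a section of a positive power of $\omega_\tau$.

\begin{proof}
Let $M=\bigoplus_\rho M_\rho$ be the contravariant Dieudonn\'e module of $A_{\bar x}$. Frobenius $\mathbf F$ maps $M_\rho$ to $M_{\sigma\rho}$, and $\mathbf V=p\mathbf F^{-1}$. The Hodge bundle is given by
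\begin{equation}\label{eq hodge}
\Omega_\rho=\mathbf VM_{\sigma\rho}/pM_\rho.
\end{equation}
The decomposition $\prod A_i$ gives a basis $(e_{\rho,i})_i$ of $M_\rho$. Up to a unit, $\mathbf Fe_{\rho,i}$ is $pe_{\sigma\rho,i}$ if $\rho\in\Phi_i$, and is $e_{\sigma\rho,i}$ otherwise.

Write $e_i=e_{\tau',i}$, and put
\[ M^-=\langle pe_1,e_2,e_3,\dots,e_n\rangle,\qquad M^+=\langle e_1,p^{-1}e_2,e_3,\dots,e_n\rangle. \]
Then $M^-\subset M_{\tau'}\subset M^+$, and $M^+/M^-\cong\mathbf k^2$. By \eqref{eq types}, each of $\mathbf FM_\tau$ and $\mathbf VM_{\sigma\tau'}$ has a basis consisting of $pe_1$, $e_2$ and, for each $i\geq3$, one of $e_i,pe_i$. So both lattices lie between $pM^+$ and $M^-$. It follows that every lattice $M'$ between $M^-$ and $M^+$ satisfies
\begin{equation}\label{eq stable}
\mathbf FM_\tau\subset M',\quad\mathbf VM'\subset M_\tau,\quad\mathbf VM_{\sigma\tau'}\subset M',\quad\mathbf FM'\subset M_{\sigma\tau'}.
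\end{equation}

For a line $M'/M^-$ in $M^+/M^-$, replace $M_{\tau'}$ by $M'$, and replace $M_{\bar\tau'}$ by the dual of $M'$ under the polarization. Frobenius permutes the archimedean places of $F$ and sends $w$ to $w'\neq w$, so it does not fix $w'$. Hence the summands adjacent to $M_{\tau'}$ and $M_{\bar\tau'}$ are unchanged. By \eqref{eq stable} and duality, the result is a self-dual Dieudonn\'e lattice with an $\calO_F$-action. The dimensions of the spaces \eqref{eq hodge} are unchanged.

The same construction, with the tautological line in $M^+/M^-$, gives a Dieudonn\'e module over the perfection $P$ of $\PP^1_{\mathbf k}$. Over a perfect base, Dieudonn\'e modules are equivalent to $p$-divisible groups (Gabber; see \cite[Th.~D]{Lau}). So we obtain an abelian scheme over $P$ with a $p$-power quasi-isogeny to $A_{\bar x}\times P$. It inherits the action, the polarization and the level structure, and defines a morphism $P\to\calS_{\mathbf k}$ through $\bar x$.

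We compute degrees in $\operatorname{Pic}(P)=\Z[1/p]$. The bundle $\Omega_{\tau'}=\mathbf VM_{\sigma\tau'}/pM'$ is an extension of a constant bundle by $pM^+/pM'\cong\calO(1)$. So it has degree $1$. The bundle $\Omega_\tau=\mathbf VM'/pM_\tau$ is an extension of $\mathbf VM'/\mathbf VM^-$ by a constant bundle. Since $\mathbf V$ is $\sigma^{-1}$-linear and $M'/M^-\cong\calO(-1)$, it has degree $-1/p$. The dual lattices form a pencil of the same kind, so the same degrees occur at $\bar\tau'$ and $\bar\tau$. The other $\Omega_\rho$ are constant.

Finally, $\calS$ is of finite presentation. So the morphism factors through a copy of $\PP^1_{\mathbf k}$ in the Frobenius tower defining $P$, and this multiplies all the degrees by a power of $p$.
\end{proof}

We need vanishing along $\gamma$ in the integral model, and not only in its special fibre.

\begin{lem}\label{lem order}
Let $\gamma:\PP^1_{\mathbf k}\to\calS_{\mathbf k}$ pass through $\bar x$. Suppose $\gamma^*\Omega^1_{\calS_{\mathbf k}}$ is a sum of line bundles of degree at most $a$, with $a>0$. Let $\calL$ be a line bundle on $\calS_W$ with $\deg\gamma^*\calL=-b<0$. Then every section $f$ of $\calL$ lies in $\mathfrak m^{\lceil b/a\rceil}\calL$, where $\mathfrak m$ is the maximal ideal of $\calO_{\calS_W,\bar x}$.
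\end{lem}

\begin{proof}
The graph of $\gamma$ is a smooth curve in the special fibre of the smooth $W$-scheme $\PP^1_W\times_W\calS_W$. Its ideal $I$ is locally generated by a regular sequence beginning with $p$. So $I^j/I^{j+1}=\Sym^j(I/I^2)$, and there is an exact sequence
\[ 0\longrightarrow\calO_{\PP^1_{\mathbf k}}\cdot p\longrightarrow I/I^2\longrightarrow\gamma^*\Omega^1_{\calS_{\mathbf k}}\longrightarrow0. \]
Hence $(I^j/I^{j+1})\otimes\calL$ is filtered by line bundles of degree at most $ja-b$. It has no non-zero section if $j<b/a$. By induction, the pullback of $f$ lies in $I^{\lceil b/a\rceil}\calL$. Now restrict to $\{t\}\times\calS_W$, where $t\in\PP^1(W)$ lifts a point of $\gamma^{-1}(\bar x)$.
\end{proof}

\section{The essential minimum on unitary Shimura varieties}\label{sec unitary}

To apply the product formula at $x$, we must bound the order of vanishing of a form at $x$ in characteristic zero. Put $N=\dim S$ and $\delta=2/(3N+3)$.

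\begin{lem}\label{lem multiplicity}
There is a constant $C$ such that, if $l\in\Z_{\geq0}^{\calT}$ and $l_{w'}>0$, then every non-zero $f\in H^0(S_\C,\omega^l)$ satisfies
\[ \ord_xf\leq C\,|l|\,(l_{w'}/|l|)^\delta. \]
\end{lem}

\begin{proof}
For a non-compact place $y$, let $\Delta_y$ be the Laplacian of the factor $X_y$, acting on the compact manifold $S(\C)$. These operators commute, and their sum $\Delta$ is elliptic.

The operator $\Delta_{w'}$ has a spectral gap on functions of mean zero. Indeed, after passing to a finite cover, such a function is a function on a congruence quotient of the archimedean points of $\mathrm{SU}(V)$. By Clozel's theorem \cite{Cl}, the trivial representation of $\mathrm{SU}(V_{w'})$ is isolated in the automorphic dual. By strong approximation, the $\mathrm{SU}(V_{w'})$-invariant functions are constant. Expand in joint eigenfunctions of the $\Delta_y$ and use Sobolev's inequality. We find that every smooth $\psi$ of mean zero is of the form $\Delta_{w'}\phi$ with
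\begin{equation}\label{eq sobolev}
\|\phi\|_\infty\leq C\|\psi\|_{H^{N+1}}.
\end{equation}

Let $u=\log\|f\|$. By the Poincar\'e--Lelong formula, $\Delta_yu=\mu_y-\alpha_yl_y$, where $\mu_y$ is a positive measure and $\alpha_y>0$ is a constant. The sum $\mu=\sum\mu_y$ is a fixed multiple of the area measure of the divisor of $f$. Since $\Delta_{w'}u$ has integral zero, its total variation is at most $Cl_{w'}$. With \eqref{eq sobolev} this gives
\begin{equation}\label{eq weak}
\Big|\int u\psi\Big|=\Big|\int\phi\,\Delta_{w'}u\Big|\leq Cl_{w'}\|\psi\|_{H^{N+1}}.
\end{equation}

Fix a coordinate ball of radius $2r_0$ around $x$. For $r\leq r_0$, let $\chi_r\geq0$ be a fixed bump function rescaled to equal $1$ on the ball of radius $r$ and to vanish outside the ball of radius $2r$. By Lelong's inequality, $\int\chi_r\,d\mu\geq C^{-1}r^{2N-2}\ord_xf$. By \eqref{eq weak} with $\psi=\Delta\chi_r$,
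\[ \int\chi_r\,d\mu=\int u\,\Delta\chi_r+\sum_y\alpha_yl_y\int\chi_r\leq Cl_{w'}r^{-N-3}+C|l|r^{2N}. \]
So $\ord_xf\leq C(l_{w'}r^{-3N-1}+|l|r^2)$. Take $r=r_0(l_{w'}/|l|)^{1/(3N+3)}$.
\end{proof}

\begin{prop}\label{prop ess unitary}
Suppose $k$ satisfies \eqref{eq bad}. There are $c,C>0$ such that, for all large integers $X$,
\[ \ess(Xh_k+h)\leq-cX\log X+CX. \]
\end{prop}

\begin{proof}
The constants in this proof may depend on $k$ and $x$, but not on $X$, $m$ or $v$. Let $\mathbf 1$ be the weight with all entries $1$. The bundle of weight $Xk+\mathbf 1$ is ample, and by \eqref{eq sum} its height is $Xh_k+h+O(1)$. Let $t$ be less than its essential minimum. Corollary~\ref{cor small} gives a non-zero section $f$ over $\calS$, of weight $l=m(Xk+\mathbf 1)$, with
\[ \log\|f\|_\iota\leq-mt+CmX \]
at all complex points. Since $l_{w'}=2m$, Lemma~\ref{lem multiplicity} gives
\begin{equation}\label{eq nu}
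\nu:=\ord_xf\leq CmX^{1-\delta}.
\end{equation}

Fix algebraic coordinates $t_1,\dots,t_N$ at $x$ and local generators of the $\omega_\rho$, all over $K$. Outside a fixed finite set of places, they are coordinates and generators along the section $x$ of $\calS$. Let $\beta\in K^\times$ be a non-zero coefficient of degree $\nu$ in the Taylor expansion of $f$. It is integral outside this finite set. At the places in the set, and at infinity, apply Cauchy's inequality on a fixed polydisc. It gives $\log|\beta|_v\leq CmX$ for finite $v$, and $\log|\iota(\beta)|\leq-mt+CmX$.

Let $v\in\mathcal P$ lie outside the finite set, above a prime $p\leq X/4$. Take $\gamma$ and $e$ as in Proposition~\ref{prop pencil}. Then
\[ \deg\gamma^*\omega^l=me\big(-Xk_w+2(p-1)\big)\leq-\tfrac12meX. \]
Also $\deg\gamma^*\det\Omega=2e(p-1)$. As $p$ is good, we may take $a=2c_1ep$ in Lemma~\ref{lem order}. So $f\in\mathfrak m^j\omega^l$ with $j\geq mX/(4c_1p)$. Since $\mathfrak m=(p,t_1,\dots,t_N)$, we get $\ord_v\beta\geq j-\nu$. By \eqref{eq nu}, there is $c_2>0$ such that
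\[ \ord_v\beta\geq\frac{mX}{8c_1p}\qquad\text{whenever }p\leq c_2X^\delta. \]

The product formula for $\beta$ now reads
\[ 0\leq-mt+CmX-\frac{mX}{8c_1[K:\Q]}\sum_{v\in\mathcal P,\ p\leq c_2X^\delta}\frac{\log\Nm v}p. \]
By \eqref{eq cheb}, this implies $t\leq-cX\log X+CX$.
\end{proof}

\begin{proof}[Proof of {\rm Theorem~\ref{th unitary}}]
If (iii) holds, then (i) follows from Lemma~\ref{lem model}, and (iv) follows by spreading out. Clearly (i) implies (ii).

Suppose (iii) fails, so that \eqref{eq bad} holds for some $w,w'$. For every $v$ in the infinite set $\mathcal P$, the bundle $\omega^k$ has degree $-ek_w<0$ on the curve of Proposition~\ref{prop pencil}. So (iv) fails.

By Proposition~\ref{prop ess unitary} and \eqref{eq sum}, for every large integer $X$ a Zariski dense set of points satisfies
\[ h_k+\frac{h^+}X\leq-c\log X+C. \]
So (ii) fails. Proposition~\ref{prop lower} gives $h_k\geq-C\log h^+-C$ at all points. Comparing the two inequalities, on this dense set $h^+$ tends to infinity uniformly with $X$, and $h^+\leq X^2$ for $X$ large. Therefore $h_k\leq-\frac c3\log h^+$ on it, for $X$ large.
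\end{proof}

\begin{proof}[Proof of {\rm Corollary~\ref{cor nef}}]
Take $[F:\Q]=6$, and let $V$ be a Hermitian plane of signatures $(1,1)$, $(1,1)$ and $(2,0)$. Then $S$ is a smooth compact quotient of the product of two discs by an irreducible lattice. Let $\calL=\omega_\tau$, with $\tau$ at a non-compact place. It has semipositive curvature, and it is neither ample nor torsion.

By \cite{MS}, $H^1(S,\calO_S)=0$. So a line bundle numerically equivalent to $\calL$ differs from it by a torsion bundle, and has the same Weil height up to a bounded function. The first assertion follows from Theorem~\ref{th unitary}. The second follows because the height attached to a nef adelic line bundle is non-negative.
\end{proof}

\end{document}
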